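# Accumulation of Spectral Gaps for Twisted Bilayer Schrödinger Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Schrödinger operator in the plane with a smooth periodic potential has finitely many spectral gaps. We ask whether this remains true when two periodic layers are superposed with a twist, and show that it fails for Baire-generic angles. More precisely, we prove that (i) for an explicit class of layers, which includes cosine lattices, infinitely many gaps accumulate at the bottom of the spectrum at every coupling, however weak; and (ii) for generic layers, even real-analytic ones, every gap edge is a limit of other gaps, so that the spectrum has uncountably many components. In both cases the integrated density of states is not Hölder continuous near these edges. The proofs rest on a covering of the spectrum by very short intervals near commensurate angles.

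## 1. Introduction

Two copies of a square or triangular lattice, rotated against each other, form the basic model of a moiré material or an optical moiré lattice. At a dense set of commensurate angles the resulting Schrödinger operator is periodic. It then has finitely many gaps, by the Bethe–Sommerfeld theorem [17]. At all other angles it is quasi-periodic, and much less is known about its spectrum as a set.

In one dimension, infinitely many gaps are typical for quasi-periodic operators. In higher dimensions the expectation has been the opposite. For trigonometric polynomial potentials with almost all frequencies, the spectrum contains a half-line [15]. For weak separable analytic potentials on $\mathbb Z^d$ with Diophantine frequencies, it is an interval [20].

Damanik, Fillman and Gorodetski [7] found limit-periodic operators in any dimension with Cantor spectrum, and asked for quasi-periodic ones. Helffer, Liu, Qu and Zhou [12] supplied them, using the separable Aubry–André model at its critical coupling. A twisted bilayer is not separable and has no known critical coupling. To our knowledge, it was open whether it can have infinitely many gaps at all.

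This work answers that question. We prove that infinitely many gaps occur for a residual set of angles at all couplings (Theorem 4.1). For generic layers, they accumulate at every gap edge (Theorem 4.2).

Two difficulties have to be overcome. Near a commensurate angle, the relative shift of the layers varies slowly in space and creates wells. But different wells sit differently on the atomic lattice, so their energy levels could fill intervals. We show that the levels agree to all orders when the wells are bounded in both position and quasi-momentum. The other difficulty is to produce such wells at an arbitrary gap edge, where the Bloch bands are unknown and may be degenerate. We do this by giving the two layers a weak common harmonic. Its second-order effect shifts each band by an explicit function of the relative shift.

**Further remarks on earlier work.**

*On multidimensional operators with many gaps.* The examples in [7, 8, 12] are separable, so their spectra are sums of one-dimensional spectra. Generic Cantor spectrum was recently obtained for lattice operators with monotone quasi-periodic potentials [14]. Neither approach applies to bilayers. For the almost Mathieu operator, category arguments in the frequency go back to [3], and the failure of Hölder continuity at Liouville frequencies is analysed in [1].

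*On adiabatic methods.* The two-scale lifting used below is due to Buslaev [5] and Gérard, Martinez and Sjöstrand [11]. Narrow bands produced by a lattice of phase-space wells were studied by Helffer and Sjöstrand for Harper's equation [13], and by Fedotov and Klopp in one dimension [9]. Theorem 3.1 is a version of this mechanism that needs no simplicity or non-degeneracy of the bands. Approximate eigenfunctions for aperiodic crystals are constructed in [16], and flat bands of bilayer graphene near commensurate angles are studied in the physics paper [18].

**Outline.** Section 2 sets up the model. Section 3 describes the spectrum near commensurate angles. Section 4 states the main theorems, Section 5 gives examples, and Section 6 lists what remains open. All proofs are in the appendices.

**Notations.** We identify $\mathbb R^2$ with $\mathbb C$ and write $G\cdot x=\operatorname{Re}(\bar Gx)$, so that $G\cdot(zx)=(\bar zG)\cdot x$. The unit circle is $\mathbb S$, and $D=-i\nabla$. The reciprocal of a lattice $\Lambda$ is $\Lambda^*=\{G: G\cdot\Lambda\subset2\pi\mathbb Z\}$. A set is residual if it contains a dense $G_\delta$. Constants $C,c>0$ may vary between occurrences.

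## 2. Schrödinger operator for twisted bilayers

Let $\mathcal R=\mathbb Z[i]$ or $\mathbb Z[e^{2\pi i/3}]$, with unit cell $\Gamma$. A *layer* is a real continuous $\mathcal R$-periodic function, with Fourier coefficients $\hat v(G)$, $G\in\mathcal R^*$. For $p=(v_1,v_2,z)$ with $z\in\mathbb S$, and a shift $b\in\mathbb R^2$, set

$$H_{p,b}=-\Delta+v_1(x)+v_2(zx+b)\quad\text{on }L^2(\mathbb R^2),\qquad \Sigma(p)=\bigcup_b\sigma(H_{p,b}).$$

The set $\Sigma(p)$ is closed, since the potential is periodic and uniformly continuous in $b$. The density of states is the measure

$$\nu_p(J)=|\Gamma|^{-2}\int_\Gamma\operatorname{Tr}\big(1_\Gamma\,1_J(H_{p,b})\,1_\Gamma\big)\,db$$

(see [19]), and the integrated density of states is $\mathcal N_p(E)=\nu_p((-\infty,E])$.

We call $z$ *commensurate* if $qz\in\mathcal R$ for some integer $q\ge1$. Such $z$ are countable and dense in $\mathbb S$, as they include $\bar\alpha/\alpha$ for all $\alpha\in\mathcal R\setminus\{0\}$.

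**Lemma 2.1.** *Give the layers the uniform topology.*

1. *If $z$ is not commensurate, then $\sigma(H_{p,b})=\Sigma(p)$ for every $b$.*
2. *The set of $p$ for which $\Sigma(p)$ misses a given compact set is open. So is the set of $p$ for which $\Sigma(p)$ meets a given open set.*
3. *The support of $\nu_p$ is $\Sigma(p)$. For bounded open $J$, the map $p\mapsto\nu_p(J)$ is lower semicontinuous.*

These facts are standard. A proof is included in Appendix A.

Now let $z_0$ be commensurate, and put $\Lambda=\mathcal R\cap\bar z_0\mathcal R$, so that $\Lambda^*=\mathcal R^*+\bar z_0\mathcal R^*$. On $\mathcal K=L^2(\mathbb R^2/\Lambda)$ consider the Bloch operators

$$\mathsf H(k,y)=(D_x+k)^2+W(x,y),\qquad W(x,y)=v_1(x)+v_2(z_0x+y).\tag{2.1}$$

Their eigenvalues $E_1(k,y)\le E_2(k,y)\le\cdots$ are continuous and periodic under $\Lambda^*\times\mathcal R$. The union of their ranges is $\Sigma(v_1,v_2,z_0)$.

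**Definition 2.2.** A compact interval $I$ is *confined* for $(v_1,v_2,z_0)$ if every connected component of the closed set

$$F(I)=\{(k,y)\in\mathbb R^4:\ \sigma(\mathsf H(k,y))\cap I\neq\emptyset\}$$

is bounded.

## 3. Flat bands near commensurate angles

An arbitrarily small extra twist collapses the spectrum in a confined interval onto few, very short intervals.

**Theorem 3.1.** *Let $v_1,v_2$ be smooth, let $z_0$ be commensurate, and let $I$ be confined. There is $\tau>0$ such that, for every integer $M\ge1$, there are $C,h_0>0$ with the following property. If $|t-1|\le\tau$ and $0<h:=|z-z_0|\le h_0$, then $\Sigma(tv_1,tv_2,z)\cap I$ is covered by at most $Ch^{-2}$ intervals of length $2h^M$.*

The proof is in Appendix B.1. For the category arguments, we record a consequence that is stable under perturbation.

Given a bounded open interval $J$ and $n\ge1$, say that $p$ has *property $S_n(J)$* if

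- (a) there are points $E'<E''<E'''$ in $J$ with $E',E'''\in\Sigma(p)$ and $E''\notin\Sigma(p)$; and
- (b) there is an open interval $J'\subset J$ with $|J'|<1/n$ and $\nu_p(J')>|J'|^{1/n}$.

By Lemma 2.1, this is an open condition on $p$.

**Corollary 3.2.** *Let $v_1,v_2$ be smooth and $z_0$ commensurate. Let $J\subset\Sigma(v_1,v_2,z_0)$ be a nonempty open interval whose closure is confined. For each $n$, the triple $(tv_1,tv_2,z)$ has property $S_n(J)$ for all $(t,z)$ near $(1,z_0)$ with $z\ne z_0$.*

The proof is in Appendix B.2.

## 4. Accumulation of gaps

A *gap edge* is a finite endpoint of a component of $\mathbb R\setminus\Sigma(p)$. In particular, $\min\Sigma(p)$ is a gap edge. We call a gap edge $e$ *fragmented* if, for every neighbourhood $U$ of $e$,

- $U$ contains infinitely many gaps, and
- $\mathcal N_p$ is not Hölder continuous of any positive order on $U$.

### 4.1. The bottom of the spectrum for explicit layers

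**Theorem 4.1.** *Let $v_1,v_2$ be smooth layers. For $j=1,2$, assume that $\hat v_j(G)\le0$ for all $G\neq0$, and that $\{G:\hat v_j(G)\neq0\}$ generates $\mathcal R^*$. Then there is a residual set $Z\subset\mathbb S$ such that, for every $z\in Z$, every $t>0$ and every $b$, the bottom of the spectrum of*

$$-\Delta+t\,v_1(x)+t\,v_2(zx+b)$$

*is fragmented. In particular, this operator has infinitely many gaps.*

The set $Z$ does not depend on the coupling $t$. The proof is in Appendix B.3.

### 4.2. All gap edges for generic layers

Let $\mathcal X$ be a Fréchet space of layers, continuously embedded in $C^0$, that contains the real trigonometric polynomials as a dense subspace. Assume that, for some $A>0$,

$$e^{-A|G|}\cos(G\cdot x+\varphi)\to0\ \text{ in }\mathcal X\quad\text{as }|G|\to\infty,\ \text{uniformly in }\varphi.\tag{4.1}$$

This covers $C^k$ for $0\le k\le\infty$. It also covers the spaces of real-analytic layers with norm $\sum_G|\hat v(G)|e^{r|G|}$, $r>0$.

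**Theorem 4.2.** *For a residual set of $p\in\mathcal X\times\mathcal X\times\mathbb S$, every gap edge of $\Sigma(p)$ is fragmented. For such $p$, the boundary of $\Sigma(p)$ is a nonempty perfect set, and uncountably many components of $\Sigma(p)$ are single points.*

By the Kuratowski–Ulam theorem, a generic pair of layers therefore has these properties at a generic angle.

The next lemma provides the wells. It is the only place where the layers are perturbed.

**Lemma 4.3.** *Let $v_1,v_2$ be trigonometric polynomials, let $z_0$ be commensurate, and let $j\ge1$. Choose linearly independent $g_1,g_2\in\mathcal R^*$ of equal length $\ell$ such that $G_i:=\bar z_0g_i\in\mathcal R^*$. For $m\in\mathbb N$ and $\varphi_1,\varphi_2\in\mathbb R$, put $\varepsilon=e^{-Am\ell}$, $\mu=\varepsilon^2/(m\ell)^2$, and*

$$\tilde v_1=v_1+2\varepsilon\sum_{i=1}^2\cos(mG_i\cdot x+\varphi_i),\qquad \tilde v_2=v_2+2\varepsilon\sum_{i=1}^2\cos(mg_i\cdot x).$$

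*As $m\to\infty$, uniformly in $k,y,\varphi_1,\varphi_2$, the $j$-th eigenvalue for the new layers satisfies*

$$\tilde E_j(k,y)=E_j(k,y)-\mu\Phi(y)+O(\mu/m),\qquad \Phi(y)=4\sum_{i=1}^2\big(1+\cos(mg_i\cdot y-\varphi_i)\big).\tag{4.2}$$

Such $g_i$ exist: if $qz_0\in\mathcal R$, take two independent shortest vectors of $q\mathcal R^*$. Lemma 4.3 and Theorem 4.2 are proved in Appendices B.4 and B.5.

**Remark 4.4 (outside input).** The proof of Theorem 4.2 uses one deep result, due to Filonov and Kachkovskiy [10]. *For a bounded real periodic potential in $\mathbb R^2$, each band function of the Schrödinger operator attains its global minimum, and its global maximum, at only finitely many quasi-momenta modulo the reciprocal lattice.* Theorem 4.1 does not need it.

## 5. Examples

**Example 1 (cosine lattices).** On the square lattice, Theorem 4.1 applies to

$$v_1=v_2=-\cos2\pi x_1-\cos2\pi x_2.$$

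A translation by $(\frac12,\frac12)$ reverses the sign of this layer, so all $t\neq0$ are covered. On the triangular lattice, the theorem applies to $-\sum_{G}\cos(G\cdot x)$, summed over the six shortest nonzero reciprocal vectors. Thus a non-separable trigonometric polynomial of arbitrarily small amplitude can have infinitely many gaps.

**Example 2 (attractive atoms).** The layer $-\sum_{R\in\mathcal R}e^{-|x-R|^2/s}$, $s>0$, has negative Fourier coefficients by Poisson summation. Theorem 4.1 applies to any two such layers.

Some hypothesis on both layers is necessary. If $v_2$ is constant and $v_1$ is smooth, the operator is periodic and has finitely many gaps.

## 6. Conclusions

The finite-gap property of periodic operators does not survive a generic twist. It fails at arbitrarily weak coupling, and for generic layers it fails at every gap edge. The integrated density of states is always log-Hölder continuous in the plane [4]. Our results show that no Hölder bound can replace this, even for analytic bilayers.

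We do not decide whether the spectrum contains a half-line at these angles, or whether it has interior points. Our angles are generic in the sense of category, and we make no claim about Lebesgue-almost every angle.

## Appendix A. Continuity of the spectrum and the density of states

*Proof of Lemma 2.1.* (1) The spectrum of $H_{p,b}$ is continuous in $b$. It is unchanged when $b$ moves by an element of $\mathcal R+z\mathcal R$. The closure of this group is invariant under a rotation of order $4$ or $6$, so it is either discrete or the whole plane. If it is discrete, then $\mathcal R$ has finite index in it, and $z$ is commensurate.

(2) We use the localization argument of [2]. Let $E\in\sigma(H_{p,b})$ and $L\ge1$. Choose a unit vector $u$ with $\|(H_{p,b}-E)u\|\le1/L$. Then $\|\nabla u\|\le C$, locally uniformly in $(E,p)$.

Fix a real smooth $\chi$, supported in the unit disc, with $\int\chi^2=1$. Put $\chi_s(x)=L^{-1}\chi((x-s)/L)$. Then

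$$\int\|\chi_su\|^2ds=1,\qquad\int\|(H_{p,b}-E)\chi_su\|^2ds\le CL^{-2}.$$

So some $\chi_su$ is an approximate eigenvector with relative error $C/L$. For $p'=(v_1',v_2',z')$, take $b'=b+(z-z')s$ and compare the two potentials on the support of $\chi_s$. This gives

$$\operatorname{dist}(E,\Sigma(p'))\le \frac CL+\sum_j\|v_j-v_j'\|_\infty+\sup_{|x-x'|\le L|z-z'|}|v_2(x)-v_2(x')|.$$

The same bound holds for $\operatorname{dist}(E,\Sigma(p))$ when $E\in\Sigma(p')$. Letting $p'\to p$ and then $L\to\infty$ proves both claims.

(3) Clearly $\nu_p$ is carried by $\Sigma(p)$. Suppose $\nu_p(J)=0$ for a bounded open $J$. Then $1_J(H_{p,b})1_\Gamma=0$ for almost every $b$. Translating by $\mathcal R$ gives $1_J(H_{p,b})=0$ for almost every $b$. By continuity in $b$, the set $J$ misses $\Sigma(p)$.

For $s>0$, the Feynman–Kac formula expresses $\int e^{-sE}d\nu_p(E)$ as $(4\pi s)^{-1}$ times the average of

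$$\exp\Big(-\int_0^s\big[v_1(x+\beta_r)+v_2(z(x+\beta_r)+b)\big]dr\Big)$$

over $x,b\in\Gamma$ and a Brownian bridge $\beta$. By dominated convergence, this is continuous in $p$. Hence $\nu_p$ is vaguely continuous in $p$, which gives the semicontinuity. ∎

## Appendix B. Proofs

### B.1. Proof of Theorem 3.1

We take $t=1$ and discuss uniformity at the end. Put $w=z-z_0$, so that $h=|w|$.

**Step 1: lifting.** On $L^2(\mathbb R^2_y;\mathcal K)$ define

$$\mathbf k=\bar wD_y,\qquad\mathcal H=(D_x+\mathbf k)^2+W(x,y).$$

Let $\mathcal D$ consist of the functions with finitely many Fourier modes in $x$ whose Fourier transform in $y$ is smooth and compactly supported. This is a core for $\mathcal H$.

Set $u_b(x)=u(x,wx+b)$, with $b$ in a cell of $w\Lambda$. The map $u\mapsto(u_b)_b$ is unitary, and it carries $\mathcal H$ to $\int^\oplus H_{p,b}\,db$. For $\lambda\in\Lambda$, the operator $H_{p,b+w\lambda}$ is a translate of $H_{p,b}$. Therefore $\sigma(\mathcal H)=\Sigma(p)$.

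For $\gamma=(G,R)\in\Lambda^*\times\mathcal R$, let $T_\gamma=T_RT_G$, where

$$(T_Ru)(x,y)=u(x,y-R),\qquad(T_Gu)(x,y)=e^{iG\cdot(w^{-1}y-x)}u(x,y).$$

These unitaries preserve $\mathcal D$ and commute with $\mathcal H$. Also, $T_G^{-1}\mathbf kT_G=\mathbf k+G$.

Fix an integer $N\ge1$. From now on, replace $v_2$ in $W$, $\mathsf H$ and $\mathcal H$ by its Fourier truncation to $|g|\le h^{-1/2}$. This changes $\mathcal H$ by $O(h^N)$ in norm, and every derivative of $W$ stays bounded uniformly in $h$. Thus, for each $E\in\Sigma(p)\cap I$, there is $u\in\mathcal D$ with

$$\|u\|=1,\qquad\|(\mathcal H-E)u\|\le Ch^N.\tag{B.1}$$

**Step 2: symbols.** For a smooth, compactly supported, operator-valued symbol $r(k,y)$, define

$$\operatorname{Op}(r)u(y)=(2\pi)^{-2}\int e^{i\xi\cdot y}\,r(\bar w\xi,y)\,\hat u(\xi)\,d\xi.$$

If $r$ takes values in the bounded operators on $\mathcal K$ and is supported in a fixed compact set, then, uniformly in $h$,

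$$\Big(\sum_\gamma\|\operatorname{Op}(r)T_\gamma u\|^2\Big)^{1/2}\le C\|r\|_{C^5}\|u\|.\tag{B.2}$$

To see this, choose cutoffs with $\zeta(k)\chi(y)=1$ on that compact set. Fourier inversion gives

$$\operatorname{Op}(r)=\int\hat r(s,\eta)\,e^{i\eta\cdot y}\chi(y)\,e^{is\cdot\mathbf k}\zeta(\mathbf k)\,ds\,d\eta,\qquad\int\|\hat r\|\le C\|r\|_{C^5}.$$

Summing first over $R$ and then over $G$,

$$\sum_\gamma\|\chi\, e^{is\cdot\mathbf k}\zeta(\mathbf k)T_\gamma u\|^2\le C\sum_G\|\zeta(\mathbf k+G)u\|^2\le C\|u\|^2.$$

Minkowski's inequality now yields (B.2).

Write $W=\sum_gW_g(x)e^{ig\cdot y}$. On $\mathcal D$ we have the exact identity

$$\operatorname{Op}(r)(\mathcal H-E)=\operatorname{Op}\big(r(\mathsf H-E)+\mathcal Er\big),\tag{B.3}$$

where

$$(\mathcal Er)(k,y)=\sum_g\big[r(k+\bar wg,y)-r(k,y)\big]W_ge^{ig\cdot y}.$$

For each $l$ we have $\|\mathcal Er\|_{C^l}\le C_lh\|r\|_{C^{l+1}}$. The support of $\mathcal Er$ lies within distance $h^{1/2}$ of the support of $\nabla r$.

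**Step 3: a cutoff around the wells.** Let $F=F(I)$, defined with the original layers, and let $Q$ be a closed cell of $\Lambda^*\times\mathcal R$. By the Šura-Bura theorem, a compact component of a locally compact Hausdorff space lies in a compact open subset. Hence $F\cap Q$ lies in a compact set $F_0\subset F$ that is open in $F$.

Choose $0\le a_0\in C_c^\infty(\mathbb R^4)$ equal to $1$ near $F_0\cup Q$ and equal to $0$ near $F\setminus F_0$. Put $a=a_0/\sum_\gamma a_0(\cdot+\gamma)$. Then

$$\sum_\gamma a(\cdot+\gamma)=1,\qquad\operatorname{supp}\nabla a\cap F=\emptyset.$$

Fix a compact neighbourhood $\mathcal U$ of $\operatorname{supp}\nabla a$ that misses $F$. On $\mathcal U$, for small $h$ and all $E\in I$, the resolvent $\mathsf R=(\mathsf H-E)^{-1}$ exists. It is uniformly bounded from $\mathcal K$ to $H^2(\mathbb R^2/\Lambda)$, and so is each of its derivatives in $(k,y)$.

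Direct differentiation and (B.3) give $[\mathcal H,\operatorname{Op}(a)]=\operatorname{Op}(c)$, where

$$c=2(\bar wD_ya)\cdot(D_x+k)-h^2\Delta_ya-\mathcal Ea.$$

Define

$$s_0=c\,\mathsf R,\qquad s_{l+1}=-(\mathcal Es_l)\mathsf R,\qquad s=s_0+\dots+s_N.$$

For small $h$, all these symbols are supported in $\mathcal U$. They take values in the bounded operators on $\mathcal K$, and each derivative of $s_l$ is $O(h^l)$. By (B.3), the sum telescopes:

$$\operatorname{Op}(s)(\mathcal H-E)=\operatorname{Op}(c+\mathcal Es_N).$$

Consequently,

$$(\mathcal H-E)\operatorname{Op}(a)=\operatorname{Op}(a+s)(\mathcal H-E)-\operatorname{Op}(\mathcal Es_N).\tag{B.4}$$

**Step 4: localization to finitely many wells.** With $u$ as in (B.1), put $\phi_\gamma=\operatorname{Op}(a)T_\gamma u$. All these functions are supported in one fixed disc in $y$. From (B.2) and (B.4),

$$\sum_\gamma\|(\mathcal H-E)\phi_\gamma\|^2\le Ch^{2N},\qquad\sum_\gamma\|(1+|\mathbf k|^2)^2\phi_\gamma\|^2\le C.\tag{B.5}$$

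The second bound holds because $(1+|\mathbf k|^2)^2\operatorname{Op}(a)$ has the symbol $(1+|k+\bar wD_y|^2)^2a$.

Since the translates of $a$ sum to one, $u=\sum_\gamma T_\gamma^{-1}\phi_\gamma$. For different $R$, the $y$-supports of the terms have bounded overlap. For the sum over $G$, apply Cauchy–Schwarz on the Fourier side, using

$$\sup_k\sum_G(1+|k+G|^2)^{-2}<\infty.$$

A second application of Cauchy–Schwarz, together with (B.5), gives

$$1\le C\sum_\gamma\|(1+|\mathbf k|^2)\phi_\gamma\|^2\le C\sum_\gamma\|\phi_\gamma\|\,\|(1+|\mathbf k|^2)^2\phi_\gamma\|\le C\Big(\sum_\gamma\|\phi_\gamma\|^2\Big)^{1/2}.$$

Comparing this with (B.5), some nonzero $\phi_\gamma$ satisfies

$$h^{-2N}\|(\mathcal H-E)\phi_\gamma\|^2+\|\mathbf k\phi_\gamma\|^2\le C\|\phi_\gamma\|^2.$$

Normalize it and call it $\phi_E$. The equation bounds $\|(D_x+\mathbf k)\phi_E\|$, so

$$\|\phi_E\|=1,\qquad\|(\mathcal H-E)\phi_E\|\le Ch^N,\qquad\|D_x\phi_E\|+h\|D_y\phi_E\|\le C.\tag{B.6}$$

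**Step 5: counting.** Take $N=2M+1$. Let $\Omega\subset\Sigma(p)\cap I$ be a maximal set of points at mutual distance at least $h^M$. Trivially $\#\Omega\le Ch^{-M}$.

By self-adjointness and (B.6), $|\langle\phi_E,\phi_{E'}\rangle|\le Ch^{N-M}$ for distinct $E,E'\in\Omega$. The Gram matrix therefore differs from the identity by $O(h)$ in norm. In particular, its norm is at most $2$.

Regard the $\phi_E$ as functions on the product of $\mathbb R^2/\Lambda$ with a fixed large torus in $y$. Let $\Pi$ project onto the Fourier modes $(G,\xi)$ with $|G|^2+h^2|\xi|^2\le B$. For a large constant $B$, (B.6) gives $\|\Pi\phi_E\|^2\ge\frac12$. Hence

$$\tfrac12\#\Omega\le\sum_{E\in\Omega}\|\Pi\phi_E\|^2\le2\operatorname{rank}\Pi\le Ch^{-2}.$$

By maximality, the intervals of radius $h^M$ centred at $\Omega$ cover $\Sigma(p)\cap I$.

Finally, we used only bounds on the derivatives of $W$ and a positive lower bound for $\operatorname{dist}(I,\sigma(\mathsf H))$ on $\mathcal U$. With the same $a$ and $\mathcal U$, these hold uniformly for $tW$ when $t$ is near $1$. ∎

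### B.2. Proof of Corollary 3.2

Let $p=(tv_1,tv_2,z)$ and divide $J$ into three equal open parts. By Lemma 2.1, for $(t,z)$ near $(1,z_0)$, each part meets $\Sigma(p)$ and has $\nu_p$-measure at least a fixed $c>0$.

Apply Theorem 3.1 with $M=2n+1$. The covering has total length $O(h^{M-2})$, which tends to zero. So the middle part contains a point outside $\Sigma(p)$, and (a) follows.

Some covering interval meets the middle part and has measure at least $ch^2$. Enlarge it to an open interval $J'$ of length $4h^M$. For small $h$ we have $J'\subset J$, $|J'|<1/n$, and

$$|J'|^{1/n}\le4h^{2+1/n}<ch^2.$$

This proves (b). ∎

### B.3. Proof of Theorem 4.1

Say that a gap edge $e$ *passes test $n$* if $S_n(J)$ holds for some $J$ with $\bar J\subset(e-\frac1n,e+\frac1n)$.

An edge that passes every test is fragmented. Indeed, by (a), every neighbourhood of $e$ contains a whole gap, and hence infinitely many. By (b), there are intervals $J_n'$ converging to $e$ with $\nu_p(J_n')/|J_n'|^\alpha\to\infty$ for every $\alpha>0$.

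**Confinement.** Fix $t>0$ and a commensurate $z_0$ with $qz_0\in\mathcal R$. Let $e=\min E_1$ for the layers $tv_1,tv_2$. We claim that

$$\{E_1=e\}\subset\Lambda^*\times q^{-1}\mathcal R.\tag{B.7}$$

Let $\psi>0$ be the ground state of $\mathsf H(0,y)$. The quadratic form of $\mathsf H(k,y)-E_1(0,y)$ at $\psi f$ equals $\int\psi^2|(D+k)f|^2$. Thus $E_1(k,y)>E_1(0,y)$ unless $k\in\Lambda^*$.

At $k=0$, in Fourier coefficients $(u_G)_{G\in\Lambda^*}$, the form of $\mathsf H(0,y)$ is

$$\sum_G|G|^2|u_G|^2+t\sum_{g,G}\hat v_1(g)\operatorname{Re}\big(\bar u_{G+g}u_G\big)+t\sum_{g,G}\hat v_2(g)\operatorname{Re}\big(e^{ig\cdot y}\bar u_{G+\bar z_0g}u_G\big).$$

By the sign assumption, no term increases when $u_G$ is replaced by $|u_G|$ and $y$ by $0$. Hence $e=E_1(0,0)$.

Suppose that $E_1(0,y)=e$, with ground state $u$. Then $(|u_G|)_G$ is a ground state of $\mathsf H(0,0)$, and equality holds in every term. If one coefficient $|u_G|$ vanished, the eigenvalue equation would force its neighbours to vanish. The steps between neighbours generate $\Lambda^*$, so no coefficient vanishes.

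The phases $\omega_G=u_G/|u_G|$ therefore satisfy

$$\omega_{G+g}=\omega_G\ \ (g\in\operatorname{supp}\hat v_1),\qquad\omega_{G+\bar z_0g}=e^{ig\cdot y}\omega_G\ \ (g\in\operatorname{supp}\hat v_2).$$

Both relations extend to all $g\in\mathcal R^*$, since each support generates this lattice. For $g\in q\mathcal R^*$ we have $\bar z_0g\in\mathcal R^*$, and so $e^{ig\cdot y}=1$. This proves (B.7).

By compactness modulo periods, for small $\mu>0$ the set $\{E_1\le e+\mu\}$ lies in a union of disjoint small balls. Hence $[e,e+\mu]$ is confined and is contained in the range of $E_1$.

**Category.** Let $Z_n$ be the set of $z$ such that, for all $t\in[1/n,n]$, the edge $\min\Sigma(tv_1,tv_2,z)$ passes test $n$. This edge is continuous in $(t,z)$ by Lemma 2.1. Passing the test is thus an open condition on $(t,z)$, and $Z_n$ is open by compactness of $[1/n,n]$.

Fix a commensurate $z_0$. For each $t_0\in[1/n,n]$, apply Corollary 3.2 to the layers $t_0v_1,t_0v_2$ and to $J=(e,e+\mu)$, with $\mu<1/(2n)$ as above. The test is then passed for all $(t,z)$ near $(t_0,z_0)$ with $z\neq z_0$. Finitely many of these neighbourhoods cover $[1/n,n]$, so $Z_n$ contains a punctured neighbourhood of $z_0$. Hence $Z_n$ is dense.

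Let $Z$ be $\bigcap_nZ_n$ with the commensurate angles removed. For $z\in Z$ and $t>0$, the bottom passes all sufficiently large tests, and hence all tests. By Lemma 2.1(1), the conclusion holds for every $b$. ∎

### B.4. Proof of Lemma 4.3

By periodicity, we may take $k$ in a bounded cell. The perturbation of $W$ is

$$\delta=\sum_{i=1}^2\big(c_ie^{imG_i\cdot x}+\bar c_ie^{-imG_i\cdot x}\big),\qquad c_i=\varepsilon\big(e^{i\varphi_i}+e^{img_i\cdot y}\big).$$

The mean of $\delta^2$ in $x$ is $\varepsilon^2\Phi(y)$. All other frequencies of $\delta^2$ have length at least $cm$.

Let $L=\max E_j+2$. Let $\Pi$ be the spectral projection of $\mathsf H=\mathsf H(k,y)$ onto $(-\infty,L]$. Its rank is uniformly bounded.

**Decay of Fourier coefficients.** Fix $B>0$, and let $\varrho(G)=e^{B\min(|G|,K)}$. Since $W$ is a trigonometric polynomial, every normalized eigenfunction $\psi\in\operatorname{Ran}\Pi$ satisfies

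$$\big\||G+k|^2\varrho\hat\psi\big\|_{\ell^2}\le C_B\|\varrho\hat\psi\|_{\ell^2},$$

uniformly in $K$. Separate the modes with $|G+k|^2\ge2C_B$ from the rest, and let $K\to\infty$. This gives $\|e^{B|G|}\hat\psi\|_{\ell^2}\le C_B'$.

It follows that $\|\Pi e^{iG\cdot x}\Pi\|\le C_B''e^{-B|G|}$ for $G\in\Lambda^*$. Taking $B$ large enough,

$$\Pi\delta\Pi=O(\varepsilon^3),\qquad\Pi\delta^2\Pi=\varepsilon^2\Phi\,\Pi+O(\varepsilon^3).\tag{B.8}$$

Note that $\varepsilon^3=O(\mu/m)$.

**The second-order term.** For $-\|W\|_\infty-1\le E\le L-1$, let $\mathsf S$ be the inverse of $\mathsf H-E$ on $\operatorname{Ran}(1-\Pi)$, extended by zero. It is uniformly bounded from $H^{-1}$ to $H^1$.

Put $\theta=\delta/(m\ell)^2$, so that $-\Delta_x\theta=\delta$. For a unit vector $\psi\in\operatorname{Ran}\Pi$,

$$\delta\psi=(\mathsf H-E)(\theta\psi)-r,\qquad r=\theta(\mathsf H-E)\psi+2D\theta\cdot(D+k)\psi.$$

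Moving one derivative off $\theta$ shows that

$$\|r\|_{H^{-1}}\le C\varepsilon m^{-2},\qquad\|\delta\psi\|_{H^{-1}}\le C\varepsilon m^{-1}.$$

Since $\mathsf S(\mathsf H-E)=1-\Pi$, these bounds and (B.8) give

$$\Pi\delta\mathsf S\delta\Pi=\Pi\delta(1-\Pi)\theta\Pi+O(\varepsilon^2m^{-3})=\mu\Phi\,\Pi+O(\mu/m).$$

**Conclusion.** For large $m$, the compression of $\mathsf H+\delta-E$ to $\operatorname{Ran}(1-\Pi)$ is at least $\frac12$, and its inverse is $\mathsf S+O(\varepsilon)$. So $\mathsf H+\delta-E$ has as many negative eigenvalues as its Schur complement on $\operatorname{Ran}\Pi$. That complement equals

$$\Pi(\mathsf H+\delta-E)\Pi-\Pi\delta\mathsf S\delta\Pi+O(\varepsilon^3)=\Pi(\mathsf H-E-\mu\Phi)\Pi+O(\mu/m).$$

Take $E=E_j-\mu\Phi\pm C\mu/m$ with $C$ large. There are then at least $j$ negative eigenvalues for the upper sign, and at most $j-1$ for the lower sign. This proves (4.2). ∎

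### B.5. Proof of Theorem 4.2

For $E\in\mathbb Q$, let $O_E^\pm$ be the set of $p$ such that $E\notin\Sigma(p)$ and $\Sigma(p)$ has a point above, respectively below, $E$. Let $e^\pm(p)$ be the nearest such point. By Lemma 2.1, $O_E^\pm$ is open and $e^\pm$ is continuous on it.

Let $U_{E,n}^\pm\subset O_E^\pm$ be the open subset on which $e^\pm(p)$ passes test $n$ of Appendix B.3. It suffices to prove that $U_{E,n}^\pm$ is dense in $O_E^\pm$. Indeed, the countably many sets $O_E^\pm\setminus U_{E,n}^\pm$ are then nowhere dense. Outside their union, every gap edge passes every test.

**The edge above $E$.** We may start from a point of $O_E^+$ with trigonometric polynomial layers and a commensurate $z_0$, since such points are dense. As $\mathbb R^4$ is connected, there is $j$ with $E_{j-1}<E<E_j$ everywhere, where $E_0=-\infty$. The edge is $e=\min E_j$.

Choose a minimizer $(k_0,y_0)$ and apply Lemma 4.3 with $\varphi_i=mg_i\cdot y_0$. Then $\Phi$ attains its maximum, $16$, at $y_0$. By (4.1), the new layers converge to the old ones in $\mathcal X$ as $m\to\infty$. For large $m$, the energy $E$ is still in the same gap, and the new edge is

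$$\tilde e=e-16\mu+O(\mu/m).$$

Put $J=(\tilde e,\tilde e+\mu)$. Where $\Phi=0$ we have $\tilde E_j>\tilde e+\mu$, so $J$ lies in the range of $\tilde E_j$. For the new layers, $F(\bar J)\subset\{\tilde E_j\le\tilde e+\mu\}$. By (4.2), every point of this set satisfies

$$E_j(k,y)\le e+2\mu,\qquad\cos(mg_i\cdot y-\varphi_i)\ge\tfrac12\quad(i=1,2).\tag{B.9}$$

The second condition shows that each component of $F(\bar J)$ has a $y$-projection of diameter at most $C/m$.

We now bound the $k$-projections. For each $y_*$, the set $\{k:E_j(k,y_*)=e\}$ is either empty or the set of global minima of a band function of $-\Delta+W(\cdot,y_*)$. By Remark 4.4, it is finite modulo $\Lambda^*$.

Hence some translate $\mathcal G$ of the grid of lines bounding the cells of $\Lambda^*$ misses this set. By compactness, there are a disc $B_*$ around $y_*$ and $\kappa>0$ such that $E_j>e+\kappa$ on $\mathcal G\times B_*$. Finitely many such discs cover $\mathbb R^2/\mathcal R$, and we take the least of their constants $\kappa$. None of these choices depends on $m$.

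For large $m$, we have $2\mu<\kappa$, and $C/m$ is below a Lebesgue number of this cover. Each component of $F(\bar J)$ then lies over a single disc. By (B.9) it misses the corresponding grid, so its $k$-projection lies in one cell. Thus $\bar J$ is confined.

Fix such an $m$ with $\mu<1/(2n)$. By Corollary 3.2 and the continuity of $e^+$, the point $(\tilde v_1,\tilde v_2,z)$ lies in $U_{E,n}^+$ for all $z\neq z_0$ near $z_0$. This proves density.

**The edge below $E$.** Here $e=\max E_j$ for a suitable $j$. At a maximizer $(k_0,y_0)$, choose $\varphi_i=mg_i\cdot y_0+\pi$, so that $\Phi(y_0)=0$. Then $\tilde e=e+O(\mu/m)$.

Take $J=(\tilde e-\mu,\tilde e)$. It lies in the range of $\tilde E_j$, because $\tilde E_j<\tilde e-\mu$ where $\Phi=16$. On $F(\bar J)$ we have

$$E_j\ge e-2\mu,\qquad\cos(mg_i\cdot y-\varphi_i)\le-\tfrac12\quad(i=1,2).$$

The preceding argument applies, using Remark 4.4 for maxima.

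**Topology of the spectrum.** The boundary of $\Sigma(p)$ is the closure of the set of gap edges. If every edge is fragmented, this nonempty closed set has no isolated point, so it is uncountable. Each component of $\Sigma(p)$ contains at most two boundary points, and only countably many components have positive length. Hence uncountably many components are single points. ∎

## References

[1] A. Avila, Y. Last, M. Shamis and Q. Zhou, *On the abominable properties of the almost Mathieu operator with well approximated frequencies*, arXiv:2110.07974.

[2] J. Avron, P. van Mouche and B. Simon, *On the measure of the spectrum for the almost Mathieu operator*, Comm. Math. Phys. 132 (1990).

[3] J. Bellissard and B. Simon, *Cantor spectrum for the almost Mathieu equation*, J. Funct. Anal. 48 (1982).

[4] J. Bourgain and A. Klein, *Bounds on the density of states for Schrödinger operators*, Invent. Math. 194 (2013).

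[5] V. S. Buslaev, *Semiclassical approximation for equations with periodic coefficients*, Russian Math. Surveys 42 (1987).

[6] R. B. Burckel, *An Introduction to Classical Complex Analysis*, Vol. 1, Academic Press, 1979 (for the Šura-Bura theorem).

[7] D. Damanik, J. Fillman and A. Gorodetski, *Multidimensional almost-periodic Schrödinger operators with Cantor spectrum*, Ann. Henri Poincaré 20 (2019).

[8] D. Damanik, J. Fillman and A. Gorodetski, *Multidimensional Schrödinger operators whose spectrum features a half-line and a Cantor set*, arXiv:2001.03875.

[9] A. Fedotov and F. Klopp, *Anderson transitions for a family of almost periodic Schrödinger equations in the adiabatic case*, Comm. Math. Phys. 227 (2002).

[10] N. Filonov and I. Kachkovskiy, *On the structure of band edges of 2-dimensional periodic elliptic operators*, Acta Math. 221 (2018).

[11] C. Gérard, A. Martinez and J. Sjöstrand, *A mathematical approach to the effective Hamiltonian in perturbed periodic problems*, Comm. Math. Phys. 142 (1991).

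[12] B. Helffer, Q. Liu, Y. Qu and Q. Zhou, *Cantor spectrum for multidimensional quasi-periodic Schrödinger operators*, Forum Math. Sigma 14 (2026), e90.

[13] B. Helffer and J. Sjöstrand, *Analyse semi-classique pour l'équation de Harper*, Mém. Soc. Math. France 34 (1988).

[14] I. Kachkovskiy, L. Parnovski and R. Shterenberg, *Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators*, arXiv:2610.00733.

[15] Yu. Karpeshina, L. Parnovski and R. Shterenberg, *Bethe–Sommerfeld conjecture and the absolutely continuous spectrum of multi-dimensional quasi-periodic Schrödinger operators*, arXiv:2010.05881.

[16] L. Meng, *Approximate eigenfunctions for some aperiodic crystals*, arXiv:2607.08320.

[17] L. Parnovski, *Bethe–Sommerfeld conjecture*, Ann. Henri Poincaré 9 (2008).

[18] M. G. Scheer, K. Gu and B. Lian, *Magic angles in twisted bilayer graphene near commensuration: Towards a hypermagic regime*, arXiv:2203.06163.

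[19] M. A. Shubin, *The spectral theory and the index of elliptic operators with almost periodic coefficients*, Russian Math. Surveys 34 (1979).

[20] A. Takase, *On the spectra of separable 2D almost Mathieu operators*, arXiv:2012.11827.
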